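\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\title[Tensor Decompositions and Proper Cocycles]{Tensor Product Decompositions for Factors of Groups with a Proper Cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an icc group with a proper cocycle into a non-amenable representation. We prove that every tensor product decomposition of $L(G)$ comes from a direct product decomposition of $G$, and that no new way of splitting $L(G)$ appears after tensoring with an arbitrary full factor. This gives unique prime factorization and cancellation. We assume neither weak amenability nor exactness of $G$, nor that the representation is mixing or tempered. The main tool is a von Neumann algebraic version of Shalom's product formula for cocycles.
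\end{abstract}

\maketitle \tableofcontents

\section*{Introduction}

The classification of II$_1$ factors asks which features of the data used to build a factor can be read off from the factor itself. For the factor $L(G)$ of an amenable icc group, Connes' theorem \cite{Co76} shows that nothing survives. For non-amenable $G$, one of the first things to look for is the product structure. Each decomposition $G=G_1\times G_2$ gives a tensor product decomposition of $L(G)$, and one wants to know if there are any others.

The simplest instance is primeness. It was proved for uncountable free groups by Popa \cite{Po83}, for finitely generated free groups by Ge \cite{Ge98}, and for icc hyperbolic groups by Ozawa \cite{Oz04}. Popa's spectral gap principle \cite{Po08} gave it for wreath products with amenable base and non-amenable acting group. Peterson \cite{Pe09} obtained it for non-amenable icc groups with an unbounded cocycle into the regular representation; see \cite{KW26} for a recent treatment of derivation methods. For the Higman--Thompson groups $T_d$ and $V_d$ it is due to de Santiago, DeBonis and Khan \cite{dSDK23}.

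Unique prime factorization began with the work of Ozawa and Popa \cite{OP04} on products of hyperbolic groups. Sizemore and Winchester \cite{SW13} proved it for products of wreath product groups. Isono \cite{Is20} and Isono and Marrakchi \cite{IM22} found factors that cannot be split even in the presence of an unknown second factor. The result closest to ours is that of Drimbe, Hoff and Ioana \cite{DHI19}: if an icc group is measure equivalent to a product of hyperbolic groups, then all tensor product decompositions of its factor come from the group. Similar conclusions hold for many amalgamated free products \cite{CdSS18} and poly-hyperbolic groups \cite{dSP18}. In these works the group is assembled from pieces of rank one, and the tensor factors are located one piece at a time.

Here we do without such pieces. Recall that a representation $\pi$ of $G$ on $H$ is \emph{amenable} if $B(H)$ has an $\Ad\pi(G)$-invariant state \cite{Be90}. Let $\mathcal C$ be the class of countable icc groups that admit a proper cocycle into a non-amenable orthogonal representation. This condition appears in \cite{OP10, BIP21}. The class $\mathcal C$ is closed under finite direct products. It contains every icc group that acts metrically properly on a CAT(0) cube complex, of finite or infinite dimension, with no invariant mean on the set of hyperplanes. Among these are Thompson's groups $T$ and $V$ \cite{Fa03} and the wreath product $\mathbb Z/2\wr\mathbb F_2$ \cite{CSV08}, which is not weakly amenable \cite{OP10}.

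\begin{thm}\label{main}
Let $G\in\mathcal C$, and suppose that $L(G)=P\ovt Q$ for II$_1$ factors $P$ and $Q$. Then there are a decomposition $G=G_1\times G_2$, a number $t>0$ and a unitary $u\in L(G)$ such that
\[
P^t=uL(G_1)u^*\qquad\text{and}\qquad Q^{1/t}=uL(G_2)u^*.
\]
In particular, $L(G)$ is prime if and only if $G$ is directly indecomposable.
\end{thm}

The second theorem is a form of Euclid's lemma. Nothing is assumed about the factor $N$ beyond fullness, that is, the absence of property Gamma.

\begin{thm}\label{euclid}
Let $G\in\mathcal C$, let $N$ be a full II$_1$ factor, and suppose that $M=L(G)\ovt N=P\ovt Q$. Then $G=G_1\times G_2$, where $G_1$ or $G_2$ may be trivial, with $L(G_1)\prec_M P$ and $L(G_2)\prec_M Q$.
\end{thm}

\begin{cor}\label{upf}
Let $G,G_1,\dots,G_n\in\mathcal C$ be directly indecomposable.
\begin{enumerate}
\item Suppose that $L(G_1)\ovt\cdots\ovt L(G_n)=Q_1\ovt\cdots\ovt Q_k$ for II$_1$ factors $Q_j$. If $k\geq n$, or if all $Q_j$ are prime, then $k=n$ and, after reordering, $Q_i$ is an amplification of $L(G_i)$.
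\item If $N_1,N_2$ are full II$_1$ factors and $L(G)\ovt N_1\simeq L(G)\ovt N_2$, then $N_1$ is an amplification of $N_2$.
\end{enumerate}
\end{cor}

Part of the argument works for cocycles that are not proper. We write $K(\pi)$ for the $L(G)$-bimodule associated with $\pi$.

\begin{thm}\label{dichotomy}
Let $G$ be an icc group that is not inner amenable, and let $\pi$ be a non-amenable orthogonal representation with $H^1(G,\pi)\neq0$. If $L(G)=P\ovt Q$, then $K(\pi)$ contains a non-zero $P$-central vector or a non-zero $Q$-central vector. Consequently:
\begin{enumerate}
\item if $\pi$ is mixing, then $L(G)$ is prime;
\item if $\pi$ is the permutation representation on $\ell^2(X)$, then $P\prec L(G_x)$ or $Q\prec L(G_x)$ for the stabilizer $G_x$ of some $x\in X$.
\end{enumerate}
\end{thm}

Popa's spectral gap argument by itself only produces \emph{almost} central vectors for $P$ or $Q$, and for a general representation these say little. Our starting point is that the Gaussian deformation of the trivial bimodule has an isolated ground state for the two commuting Laplacians of $P$ and $Q$. This forces the bimodule generated by the ground state to be an external tensor product. Differentiating, we turn almost central vectors into central ones. We then show that the resulting decomposition of $K(\pi)$ comes from a decomposition of $\pi$. The outcome, Theorem \ref{split}, is modelled on Shalom's splitting theorem for cocycles of product groups \cite{Sh00}. To pass from there to subgroups we use \cite{Io12, DHI19}, and for Theorem \ref{euclid} we use the flip automorphisms of \cite{IM22}.

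The method needs a deformation, so it says nothing about property (T) groups. It does not decide whether prime factorization is unique for all full II$_1$ factors.

\section{Preliminaries}

All groups are countable, and all von Neumann algebras and Hilbert spaces are separable.

\medskip
\noindent\textbf{Intertwining and Tensor Factors:} We use Popa's criterion in the following form.

\begin{thm}[Popa, \cite{Po06}]\label{popa}
For von Neumann subalgebras $A,B$ of a tracial von Neumann algebra $M$, the following are equivalent.
\begin{enumerate}
\item There are a projection $r\in A$, a normal $*$-homomorphism $\psi:rAr\to B$ and a non-zero partial isometry $v\in Mr$ with $\psi(x)v=vx$ for all $x\in rAr$.
\item $L^2\langle M,e_B\rangle$ contains a non-zero $A$-central vector.
\item No sequence $u_n\in\U(A)$ satisfies $\|E_B(xu_ny)\|_2\to0$ for all $x,y\in M$.
\end{enumerate}
\end{thm}

We then write $A\prec_MB$, or simply $A\prec B$. We write $A\prec^sB$ if $Ar\prec B$ for every non-zero projection $r\in A'\cap M$. For a regular subalgebra $A$ of a factor the two relations agree \cite[Lemma 2.4]{DHI19}.

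A \emph{tensor factor} of a II$_1$ factor $M$ is a subfactor $X$ with $M=X\ovt X^c$, where $X^c=X'\cap M$. We write $X\sim Y$ if the tensor factors $X$ and $Y$ are stably unitarily conjugate, that is, unitarily conjugate after amplification. By \cite{OP04} and \cite[Section 3]{IM22},
\begin{equation}\label{tf}
X\prec Y\iff Y^c\prec X^c\iff X\sim Y_0\text{ for some tensor factor $Y_0$ of $Y$},
\end{equation}
and $X\sim Y$ if and only if $X\prec Y$ and $Y\prec X$.

\medskip
\noindent\textbf{Laplacians:} By \cite{Co76}, a tensor product of two II$_1$ factors is full if and only if both are full. Moreover, a full factor $Q$ contains a finite set of unitaries whose action by conjugation on $L^2(Q)\ominus\C1$ has spectral gap. We extend this set to a $\|\cdot\|_2$-dense sequence $(q_k)_{k\geq1}$ in $\U(Q)$. On every $Q$-bimodule we define a bounded positive operator $D_Q$ by
\[
\langle D_Q\zeta,\zeta\rangle=\sum_k2^{-k}\|q_k\zeta-\zeta q_k\|^2 .
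\]
It belongs to the $C^*$-algebra generated by the left and right actions, and its kernel is the space of $Q$-central vectors. It has the same spectrum on a bimodule and on its conjugate. A bounded sequence of vectors, possibly in different bimodules, is \emph{almost $Q$-central} if $\langle D_Q\zeta_n,\zeta_n\rangle\to0$.

The symbol $\boxtimes$ denotes the external tensor product of bimodules. If $M=P\ovt Q$ and $Z$ is an $M$-bimodule, then the space $Z_0$ of $Q$-central vectors is a $P$-bimodule. Since $Q$ is a factor, the $M$-bimodule generated by $Z_0$ is $Z_0\boxtimes L^2(Q)$.

For an $M$-bimodule $Y$, let $\T(Y)$ be the commutant of the right action, with its canonical trace $\Tr$. Thus $L^2(\T(Y))=Y\otimes_M\overline Y$. A unit vector $\zeta\in Y\otimes_MZ$ defines a normal state $\Tr(h^2\,\cdot\,)$ on $\T(Y)$, where $h\geq0$. By the Powers--St{\o}rmer inequality,
\begin{equation}\label{ps}
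\|uh-hu\|_2^2\leq2\|u\zeta-\zeta u\|\qquad(u\in\U(M)).
\end{equation}

\medskip
\noindent\textbf{Bimodules from Representations:} Let $M=L(G)\ovt N$ with $N$ tracial, and write $x=\sum_gu_g\otimes x_g$ for the Fourier expansion of $x\in M$. A unitary representation $\sigma$ of $G$ on $H_\sigma$ gives a normal homomorphism
\[
\Delta_\sigma:M\to B(H_\sigma)\ovt M,\qquad \Delta_\sigma(u_g\otimes a)=\sigma(g)\otimes u_g\otimes a .
\]
It is implemented on $H_\sigma\otimes L^2(M)$ by the unitary $\sum_g\sigma(g)\otimes1_{\{g\}}$, where $1_{\{g\}}\in\ell^\infty(G)$. Hence $\Delta_\sigma(x)$ depends strongly continuously on $\sigma$.

Let $K(\sigma)$ be the space $H_\sigma\otimes L^2(M)$ with left action $\Delta_\sigma$ and the standard right action. For any bimodule $Z$ we have $K(\sigma)\otimes_MZ=H_\sigma\otimes Z$, where $B(H_\sigma)\ovt M$ acts through the left action on $Z$. In particular $K(\sigma)\otimes_MK(\sigma')=K(\sigma\otimes\sigma')$. Also $\overline{K(\sigma)}\simeq K(\overline\sigma)$. Orthogonal representations are complexified when we apply $K$.

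\begin{lem}\label{mixing}
If $\sigma$ is mixing and $A\subset M$ has a non-zero central vector in $K(\sigma)$, then $A\prec N$.
\end{lem}

\begin{proof}
Otherwise there are $w_n\in\U(A)$ with $\|(w_n)_g\|_2\to0$ for every $g$. For $v,v'\in H_\sigma$ and $x,x'\in M$ we have
\[
|\langle w_n(v\otimes x)w_n^*,v'\otimes x'\rangle|^2\leq\|x\|^2\|x'\|^2\sum_g|\langle\sigma(g)v,v'\rangle|^2\|(w_n)_g\|_2^2\to0.
\]
So $w_n\zeta w_n^*\to0$ weakly for every $\zeta\in K(\sigma)$.
\end{proof}

\noindent\textbf{Deformation from a Cocycle:} Let $\pi$ be a non-amenable orthogonal representation of $G$ on $H$. By \cite{Be90} (see also \cite[Lemma 3.2]{Po08}), there are a finite set $S\subset G$ and $\kappa>0$ such that
\begin{equation}\label{gap}
\max_{s\in S}\|(\pi\otimes\sigma)(s)\zeta-\zeta\|\geq\kappa\|\zeta\|
\end{equation}
for all unitary representations $\sigma$ and all vectors $\zeta$.

Let $G\curvearrowright\Omega$ be the Gaussian action of $\pi$, let $\pi_0$ be its Koopman representation, and let $\widehat v\in L^2(\Omega)$ be the Gaussian variable of $v\in H$. We identify the complexification $H_\C$ with the complex span of the $\widehat v$. On $L^2(\Omega)\ominus\C1$, the representation $\pi_0$ is the sum of the positive symmetric powers of $\pi$. It is therefore contained in a representation $\pi\otimes\sigma$, and it also satisfies \eqref{gap}.

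Given a cocycle $b:G\to H$, we follow \cite{PS12, Si11} and put
\[
\pi_t(g)=\exp(it\,\widehat{b(g)})\,\pi_0(g)\qquad(t\in\mathbb R).
\]
This is a unitary representation, $\overline{\pi_t}\simeq\pi_{-t}$, and
\[
\langle\pi_t(g)e^{i\widehat v},e^{i\widehat w}\rangle=\exp(-\|tb(g)+\pi(g)v-w\|^2/2).
\]
So $\pi_t$ is mixing if $b$ is proper and $t\neq0$. All the bimodules $K(\pi_t)$ live on the same Hilbert space and have the same right action. Their left actions converge strongly as $t\to0$. We write $\xi_0$ for the vector $1\otimes1$, and for its analogue in $K(\pi_t\otimes\pi_{-t})$. For $x\in M$ we have, in $K(\pi_t)$,
\begin{equation}\label{displ}
\|x\xi_0-\xi_0x\|^2=2\sum_g\|x_g\|_2^2\big(1-e^{-t^2\|b(g)\|^2/2}\big).
\end{equation}

\begin{defn}
A von Neumann subalgebra of $M$ is \emph{$b$-bounded} if \eqref{displ} tends to $0$ uniformly on its unit ball as $t\to0$.
\end{defn}

\begin{lem}\label{constants}
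Let $t_n\to0$, let $\sigma_n$ be unitary representations, and let $\zeta_n\in L^2(\Omega)\otimes H_{\sigma_n}$ be unit vectors such that
\[
\delta_n=\max_{s\in S}\|(\pi_{t_n}\otimes\sigma_n)(s)\zeta_n-\zeta_n\|\to0 .
\]
Then the distance from $\zeta_n$ to $1\otimes H_{\sigma_n}$ tends to $0$.
\end{lem}

\begin{proof}
Regard $\zeta_n$ as a vector valued function on $\Omega$. Its pointwise norm is moved by at most $\delta_n$ under $\pi_0(S)$, so it is within $\delta_n/\kappa$ of a constant in $[0,1]$. Hence
\[
\|(\pi_{t_n}\otimes\sigma_n)(s)\zeta_n-(\pi_0\otimes\sigma_n)(s)\zeta_n\|\leq|t_n|\,\|b(s)\|+2\delta_n/\kappa .
\]
Thus $\zeta_n$ is almost $S$-invariant for $\pi_0\otimes\sigma_n$, and \eqref{gap} applies on the orthogonal complement of $1\otimes H_{\sigma_n}$.
\end{proof}

\section{Intertwining Techniques for Cocycle Deformations}

In this section $G$ is icc and not inner amenable, $\pi$ is non-amenable, and $b$ is a cocycle that is not a coboundary. We let $M=L(G)\ovt N$, where $N$ is $\C$ or a full II$_1$ factor. Since $L(G)$ is full \cite{Ef75}, so is $M$. We fix a decomposition $M=P\ovt Q$ into II$_1$ factors. They are full, and we have Laplacians $D_P$ and $D_Q$, defined by sequences $(p_k)$ and $(q_k)$. Every statement below also holds with $P$ and $Q$ exchanged.

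\begin{lem}\label{unique}
Let $t_n\to0$. Let $\zeta_n$ be unit vectors in $K(\pi_{t_n})$, or in $K(\pi_{t_n}\otimes\pi_{-t_n})$, that are almost $P$-central and almost $Q$-central. Then the distance from $\zeta_n$ to $\C\xi_0$ tends to $0$.
\end{lem}

\begin{proof}
The operator $D_P+D_Q$ has spectral gap on $L^2(M)\ominus\C1$. By \eqref{ps} with $Y=L^2(M)$, the states $x\mapsto\langle x\zeta_n,\zeta_n\rangle$ therefore converge to $\tau$ in norm. The same holds for the states $x\mapsto\langle\zeta_nx,\zeta_n\rangle$. Since the $p_k$ and $q_k$ generate a $\|\cdot\|_2$-dense $*$-subalgebra, it follows that $\|x\zeta_n-\zeta_nx\|\to0$ for every $x\in M$.

Taking $x=u_s$ and applying Lemma \ref{constants} to each copy of $\Omega$, we get $\zeta_n=1\otimes\zeta_n'+o(1)$ with $\zeta_n'\in L^2(M)$. The convergence of the right hand states gives $|\zeta_n'|\to1$ in $L^2(M)$, so we may take $\zeta_n'=w_n\in\U(M)$. Since $\pi_{\pm t_n}(g)1\to1$, the $w_n$ asymptotically commute with every $u_g$ and with every element of $N$. They are asymptotically scalar because $M$ is full.
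\end{proof}

The next proposition is the basis of everything that follows.

\begin{prop}\label{ground}
There is $c>0$ such that for every small $t>0$ there is a unit vector $\xi_t\in K(\pi_t)$ with the following properties.
\begin{enumerate}
\item $\xi_t$ spans the range of $1_{[0,c]}(D_P)1_{[0,c]}(D_Q)$, and $\xi_t\to\xi_0$ as $t\to0$.
\item The $M$-bimodule $L_t$ generated by $\xi_t$ has the form $L_P\boxtimes L_Q$, where $\xi_t=\xi_P\otimes\xi_Q$ and the vectors $\xi_P,\xi_Q$ generate the $P$-bimodule $L_P$ and the $Q$-bimodule $L_Q$.
\item $D_Q\xi_t=\lambda_t\xi_t$ with $\lambda_t\to0$, and $\lambda_t$ is the only point of $[0,c]$ in the spectrum of $D_Q$ on $L_t$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{unique} there is $c>0$ such that, for small $t$, no unit vector $\zeta\in K(\pi_t)$ with $\langle(D_P+D_Q)\zeta,\zeta\rangle\leq2c$ is orthogonal to $\xi_0$. Put $E=1_{[0,c]}(D_P)$ and $F=1_{[0,c]}(D_Q)$. These projections commute, and $EF$ has rank at most one. As $t\to0$ we have $\langle(D_P+D_Q)\xi_0,\xi_0\rangle\to0$, so $EF\xi_0\to\xi_0$. Let $\xi_t$ be the normalization of $EF\xi_0$. It is an eigenvector of $D_Q$, and its eigenvalue $\lambda_t$ tends to $0$.

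Let $x$ and $y$ belong to the von Neumann algebras generated by the left and right actions of $P$ and of $Q$, respectively. Since $x$ commutes with $F$, the vector $Ex\xi_t$ lies in the range of $EF$. Arguing in the same way for $y$, we get
\[
Ex\xi_t=\langle x\xi_t,\xi_t\rangle\xi_t,\qquad Fy\xi_t=\langle y\xi_t,\xi_t\rangle\xi_t .
\]
Therefore
\[
\langle xy\xi_t,\xi_t\rangle=\langle ExFy\xi_t,\xi_t\rangle=\langle x\xi_t,\xi_t\rangle\langle y\xi_t,\xi_t\rangle,
\]
which proves (2). Moreover $Fxy\xi_t$ is a multiple of $x\xi_t$, and $D_Qx\xi_t=\lambda_tx\xi_t$. This proves (3).
\end{proof}

For the rest of the section we take $N=\C$. We enlarge $S$ so that it is symmetric and has spectral gap for the conjugation action on $\ell^2(G\setminus\{e\})$. By \eqref{gap} the operator $\sum_{s\in S}(1-\pi(s))$ is invertible. After adding a coboundary to $b$, we may therefore assume that
\begin{equation}\label{harmonic}
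\sum_{s\in S}b(s)=0 .
\end{equation}
We then replace $H$ by the closed linear span of $b(G)$, which is a non-zero invariant subspace. These changes affect neither \eqref{gap} nor the properness of $b$. All the objects above now refer to the new pair $(\pi,b)$.

\begin{prop}\label{linear}
For small $t>0$ we have $L_t=K(\ell_t)$, where $\ell_t$ is a subrepresentation of $\pi_t$. Moreover:
\begin{enumerate}
\item the projections $\varepsilon_t$ onto the space of $\ell_t$ satisfy $\varepsilon_tv\to v$ for all $v\in H_\C$;
\item if $\ell_t(g)=1$ along a sequence $t\to0$, then $b(g)=0$;
\item the spectrum of $D_Q$ on $K(\pi)$ does not meet $(0,c)$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the self-adjoint contraction $A_t\zeta=|S|^{-1}\sum_{s\in S}u_s\zeta u_s^*$ on $K(\pi_t)$. By Lemma \ref{constants} and the choice of $S$, unit vectors that are almost fixed by $A_t$ are close to $\C\xi_0$ when $t$ is small. So there is $c'>0$ such that $1_{[1-c',1]}(A_t)$ has rank at most one for small $t$. By \eqref{harmonic} we have $\|\xi_0-A_t\xi_0\|=O(t^2)$. Since $A_t$ preserves $L^2(\Omega)\otimes1$, it follows that the range of this projection is spanned by a vector $\eta_t\otimes1$ with $\|\eta_t-1\|=O(t^2)$.

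Let $\ell_t$ be the subrepresentation generated by $\eta_t$. Then $K(\ell_t)$ is the bimodule generated by $\eta_t\otimes1$. The projection onto any sub-bimodule commutes with $A_t$, $D_P$ and $D_Q$. So each of the vectors $\eta_t\otimes1$ and $\xi_t$ either belongs to that sub-bimodule or is orthogonal to it. The two vectors are not orthogonal to each other, so they generate the same bimodule.

For every $g\in G$ we have
\[
t^{-1}(\pi_t(g)\eta_t-\eta_t)\to i\,\widehat{b(g)}\qquad\text{in }L^2(\Omega).
\]
This gives (1) and (2). For (3), let $f$ be continuous with compact support in $(0,c)$. By Proposition \ref{ground}, $f(D_Q)$ vanishes on $L_t$ for small $t$. The operators $D_Q$ on $K(\pi_t)$ converge strongly to the operator $D_Q$ on $K(\pi_0)$. By (1) we conclude that $f(D_Q)=0$ on $K(\pi)=H_\C\otimes L^2(M)$.
\end{proof}

We need the gap in (3) to survive tensor products. The following lemma says that tensoring with $L_t$ cannot create almost central vectors.

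\begin{lem}\label{cancel}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $Z$ is an $M$-bimodule on which $D_Q\geq\varepsilon$, then $D_Q\geq\delta$ on $L_t\otimes_MZ$ for $0<t\leq\delta$, and also on $K(\pi)\otimes_MZ$.
\end{lem}

\begin{proof}
The second assertion follows from the first by letting $t\to0$ on the space $L^2(\Omega)\otimes Z$ and using Proposition \ref{linear}(1). Suppose that the first fails. Then we have $t_n\to0$, bimodules $Z_n$ on which $D_Q\geq\varepsilon$, and almost $Q$-central unit vectors $\zeta_n\in L_{t_n}\otimes_MZ_n$. We drop the index $n$, and all limits are taken as $n\to\infty$. Note that $\T(L_t)=\T(L_P)\ovt\T(L_Q)$.

Write $\langle\xi_Qy,\xi_Q\rangle=\tau(d^2y)$ for $y\in Q$, with $d\in L^2(Q)_+$. Since $\xi_t\to\xi_0$, we have $\|d-1\|_2\to0$. The formula $v(dy)=\xi_Qy$ defines a right $Q$-modular partial isometry $v:L^2(Q)\to L_Q$, and $\|v(1)-\xi_Q\|\to0$. As $\xi_Q$ is almost $Q$-central, for every $k$ we get
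\begin{equation}\label{almost}
\|q_kv^*-v^*q_k\|_{2,\Tr}=\|q_kv-vq_k\|_{2,\Tr}=\|q_kv(1)-v(1)q_k\|\to0 .
\end{equation}
Thus $f_Q=vv^*\in\T(L_Q)$ is an almost $Q$-central projection with $\Tr(f_Q)\to1$. We define $f_P\in\T(L_P)$ in the same way.

Let $\omega=\Tr(h^2\,\cdot\,)$ be the state on $\T(L_Q)$ given by $\zeta$. As in \eqref{ps}, $h$ is almost $Q$-central. So $f_P\otimes h$ and $f_P\otimes f_Q$ are positive vectors of
\[
L^2(\T(L_t))\simeq K(\ell_t\otimes\overline{\ell_t})\subset K(\pi_t\otimes\pi_{-t}),
\]
their norms tend to $1$, and they are almost central for both $P$ and $Q$. By Lemma \ref{unique} they are asymptotically proportional. By positivity $\|h-f_Q\|_2\to0$, and hence
\begin{equation}\label{state}
\|\omega-\Tr(f_Q\,\cdot\,)\|\to0 .
\end{equation}

Regard $v^*$ as a right $M$-modular map from $L_t$ to $L_P\boxtimes L^2(Q)$, and put $\zeta'=(v^*\otimes1)\zeta$. Then $\|\zeta'\|^2=\omega(f_Q)\to1$, and
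\[
\|q_k\zeta'-\zeta'q_k\|\leq\omega\big(|q_kv^*-v^*q_k|^2\big)^{1/2}+\|q_k\zeta-\zeta q_k\|\to0
\]
by \eqref{almost} and \eqref{state}. The right $P$-module $L_P$ embeds into $\ell^2\otimes L^2(P)$. So $(L_P\boxtimes L^2(Q))\otimes_MZ$ embeds into $\ell^2\otimes Z$ as a $Q$-bimodule, and $D_Q\geq\varepsilon$ on it. This contradicts the existence of $\zeta'$.
\end{proof}

Let $z$ be the projection of $K(\pi)$ onto the sub-bimodule generated by the $Q$-central vectors, and put $Y=(1-z)K(\pi)$. We have $zK(\pi)=K_P\boxtimes L^2(Q)$ for a $P$-bimodule $K_P$.

\begin{prop}\label{stable}
\begin{enumerate}
\item There is $\delta>0$ such that $D_Q\geq\delta$ on $L_t\otimes_MY$ for $0<t\leq\delta$, and on $Y\otimes_MZ$ for every $M$-bimodule $Z$.
\item Let $\pi'$ be an orthogonal subrepresentation of $\pi$, and let $b'$ be the corresponding component of $b$. If $K(\pi')$ has no non-zero $Q$-central vector, then $P$ is $b'$-bounded.
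\end{enumerate}
\end{prop}

\begin{proof}
(1) By Proposition \ref{linear}(3), $D_Q\geq c$ on $Y$, and hence on $\overline Y$. Lemma \ref{cancel} gives $\delta_0>0$ such that $D_Q\geq\delta_0$ on $L_t\otimes_MY$ for $t\leq\delta_0$, and on $Y\otimes_M\overline Y\subset K(\pi)\otimes_M\overline Y$. If $\zeta\in Y\otimes_MZ$ is a unit vector and $h$ is as in \eqref{ps}, then
\[
\delta_0\leq\langle D_Qh,h\rangle\leq2\langle D_Q\zeta,\zeta\rangle^{1/2}.
\]

(2) This is now Popa's spectral gap argument \cite{Po08}. Let $\Omega'$ be the Gaussian space of $\pi'$ and let $\widetilde M=L^\infty(\Omega')\rtimes G$. Let $\alpha_t$ be the automorphism of $\widetilde M$ that fixes $L^\infty(\Omega')$ and sends $u_g$ to $\exp(it\,\widehat{b'(g)})u_g$. The bimodule $L^2(\widetilde M)\ominus L^2(M)$ is contained in $K(\pi')\otimes_MK(\sigma)$ for some $\sigma$. Our hypothesis gives $K(\pi')\subset Y$, so $D_Q\geq\delta$ on this bimodule.

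If $x\in P$ and $\|x\|\leq1$, then $\|[q_k,\alpha_t(x)]\|_2\leq2\|\alpha_t(q_k)-q_k\|_2$. Hence
\[
\delta\sum_g|x_g|^2\big(1-e^{-t^2\|b'(g)\|^2}\big)=\delta\|\alpha_t(x)-E_M(\alpha_t(x))\|_2^2\leq4\sum_k2^{-k}\|\alpha_t(q_k)-q_k\|_2^2 .
\]
The right hand side does not depend on $x$, and it tends to $0$ with $t$.
\end{proof}

A priori $z$ is just an element of $B(H_\C)\ovt M$. The last step in this section is to show that it comes from the representation.

\begin{thm}\label{split}
Suppose that $b$ is proper. Then there is an orthogonal decomposition $\pi=\pi^{(1)}\oplus\pi^{(2)}$, with corresponding decomposition $b=b_1\oplus b_2$, such that $Q$ is $b_1$-bounded and $P$ is $b_2$-bounded.
\end{thm}

\begin{proof}
Take $\delta$ from Proposition \ref{stable}, and let $t\leq\delta$ be so small that $\lambda_t<\delta$. In $K(\pi\otimes\ell_t)$, consider the sub-bimodule $V$ generated by the eigenvectors of $D_Q$ with eigenvalue $\lambda_t$. We compute the projection onto $V$ in two ways.

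First, $K(\pi\otimes\ell_t)=K(\pi)\otimes_ML_t$. The summand
\[
zK(\pi)\otimes_ML_t=(K_P\otimes_PL_P)\boxtimes L_Q
\]
is generated by the eigenvectors $\zeta\otimes\xi_Q$. The complementary summand $Y\otimes_ML_t$ contains no such eigenvector, because $D_Q\geq\delta$ there. So the projection onto $V$ is $(\id\otimes\Delta_{\ell_t})(z)$.

Second, exchanging the spaces of $\pi$ and $\ell_t$ identifies $K(\pi\otimes\ell_t)$ with $L_t\otimes_MK(\pi)$. The summand $L_t\otimes_MzK(\pi)=(L_P\otimes_PK_P)\boxtimes L_Q$ is again generated by eigenvectors, and $D_Q\geq\delta$ on $L_t\otimes_MY$. So the projection onto $V$ is $z$, acting trivially on the space of $\ell_t$.

Write $z=\sum_gz_g\otimes u_g$ with $z_g\in B(H_\C)$. Comparing the Fourier coefficients of the two expressions, we get
\[
z_g\otimes\ell_t(g)=z_g\otimes1\qquad\text{for all $g\in G$ and all small $t$}.
\]
If $z_g\neq0$, then $\ell_t$ is trivial on the conjugacy class of $g$ for all small $t$. By Proposition \ref{linear}(2), $b$ vanishes on this class. The class is then finite because $b$ is proper, and so $g=e$.

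Thus $z=z_e\otimes1$, where $z_e$ is a projection commuting with $\pi$. The antiunitary $J(v\otimes u_g)=\pi(g^{-1})\overline v\otimes u_g^*$ on $K(\pi)$ satisfies $J(x\zeta y)=y^*J(\zeta)x^*$. It preserves the $Q$-central vectors, and so it commutes with $z$. Hence $z_e$ commutes with complex conjugation and preserves $H$. Let $\pi^{(1)}$ and $\pi^{(2)}$ be the restrictions of $\pi$ to $z_eH$ and $(1-z_e)H$.

By construction $K(\pi^{(2)})=Y$ has no non-zero $Q$-central vector. If $K(\pi^{(1)})=K_P\boxtimes L^2(Q)$ had a non-zero $P$-central vector, then so would $K_P$. This would give a non-zero $M$-central vector in $K(\pi)$, contrary to \eqref{gap}. We conclude by applying Proposition \ref{stable}(2) twice.
\end{proof}

\section{Proof of Main Theorems}

To pass from subalgebras to subgroups we need two results from the literature. The first is Ioana's ultrapower technique \cite{Io12}, in the form of \cite[Theorem 4.1]{DHI19}. The second is \cite[Theorem 6.1]{DHI19}. Let $\Delta:L(G)\to L(G)\ovt L(G)$ be the comultiplication $\Delta(u_g)=u_g\otimes u_g$.

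\begin{thm}[\cite{Io12, DHI19}]\label{dhi}
Let $G$ be an icc group and $M=L(G)$.
\begin{enumerate}
\item If $A,B\subset M$ satisfy $\Delta(A)\prec M\ovt B$, then there is a decreasing sequence of subgroups $\Sigma_k<G$ such that $A\prec L(\Sigma_k)$ for all $k$, and $B'\cap M\prec L(\bigcup_kC_G(\Sigma_k))$.
\item Let $M=P_1\ovt P_2$. Suppose that there are subgroups $\Sigma_i<G$ with $P_i\prec^sL(\Sigma_i)$ and $L(\Sigma_i)\prec^sP_i$ for $i=1,2$. Then there are a decomposition $G=G_1\times G_2$, a number $t>0$ and $u\in\U(M)$ with $P_1^t=uL(G_1)u^*$ and $P_2^{1/t}=uL(G_2)u^*$.
\end{enumerate}
\end{thm}

The hypotheses will be checked by means of two lemmas.

\begin{lem}\label{locate}
In the situation of Theorem \ref{split}, let $B$ be a tracial von Neumann algebra. Then every $b_2$-bounded subalgebra $A\subset L(G)\ovt B$ satisfies $A\prec^sP\ovt B$.
\end{lem}

\begin{proof}
Let $K_j$ be the $L(G)$-bimodule $K(\pi_t^{(j)})$ constructed from $b_j$. Given $\varepsilon>0$, choose $t>0$ such that \eqref{displ} is at most $\varepsilon^2$ for $b_1$ on $\U(Q)$, and for $b_2$ on $\U(P)$ and $\U(A)$. Averaging $\xi_0$ over unitaries gives a $Q$-central vector $\xi_1\in K_1$ and a $P$-central vector $\xi_2\in K_2$, both within $\varepsilon$ of $\xi_0$.

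Fix an orthonormal basis $(e_i)$ of $L^2(P\ovt B)$ consisting of elements of $P\ovt B$. Let $w\in\U(A)$ and write $w=\sum_ia_i\otimes e_i$ with $a_i\in Q$. Then $\sum_ia_i^*a_i=\sum_ia_ia_i^*=1$, so
\[
\sum_i\|a_i\zeta\|^2=\sum_i\|\zeta a_i\|^2=\|\zeta\|^2
\]
for every vector $\zeta$ of every $Q$-bimodule. Since $\xi_1$ commutes with the $a_i$, this gives
\[
\sum_i\|a_i\xi_0-\xi_0a_i\|^2\leq(2\varepsilon)^2\qquad\text{in }K_1.
\]
The vector $\xi_2\otimes1\in K_2\boxtimes L^2(B)$ is $P\ovt B$-central, so it generates the bimodule $\overline{Q\xi_2Q}\boxtimes L^2(P\ovt B)$. Therefore
\[
\sum_i\|a_i\xi_2-\xi_2a_i\|^2=\|w(\xi_2\otimes1)-(\xi_2\otimes1)w\|^2\leq(3\varepsilon)^2 ,
\]
and consequently $\sum_i\|a_i\xi_0-\xi_0a_i\|^2\leq(5\varepsilon)^2$ in $K_2$.

Consider the probability measure $m(g)=\sum_i|\tau(a_iu_g^*)|^2$ on $G$, and the set
\[
X=\{g\in G:\ t^2\|b_1(g)\|^2\leq2\text{ and }t^2\|b_2(g)\|^2\leq2\}.
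\]
This set is finite because $b$ is proper, and it does not depend on $w$. By \eqref{displ} and the two estimates, $m(X)\geq1-29\varepsilon^2$. Let $F$ be the projection of $L^2(Q)$ onto the span of $\{E_Q(u_g):g\in X\}$. Then $m(X)\leq\sum_i\|Fa_i\|_2^2$, so
\[
\|w-(F\otimes1)w\|_2\leq6\varepsilon\qquad\text{for all }w\in\U(A).
\]

Now let $r$ be a projection in the relative commutant of $A$ such that $Ar\nprec P\ovt B$. Theorem \ref{popa} gives $w_n\in\U(A)$ with $(F\otimes1)(w_nr)\to0$. Then $\tau(r)=\langle w_nr,w_n\rangle\leq6\varepsilon+o(1)$. Since $\varepsilon$ was arbitrary, $r=0$.
\end{proof}

The second lemma is a spectral gap argument of the kind used in \cite{IM22, Dr21}.

\begin{lem}\label{commutant}
Let $M=P\ovt Q$ be a II$_1$ factor with $Q$ a full II$_1$ factor. Let $B_k\subset M$ be increasing subalgebras with $Q\prec(\bigcup_kB_k)''$, and let $A_k\subset B_k'\cap M$ be subalgebras. Then $A_k\prec P$ for all large $k$.
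\end{lem}

\begin{proof}
Take $r\in Q$, $\psi:rQr\to(\bigcup_kB_k)''$ and $v$ as in Theorem \ref{popa}, and put $e=vv^*$. For $a\in\U(A_k)$ and $x\in rQr$ we have
\[
\|[x,v^*av]\|_2\leq2\|\psi(x)-E_{B_k}(\psi(x))\|_2 .
\]
Since $rQr$ is full, the distance from $v^*av\in P\ovt rQr$ to $Pr$ tends to $0$ as $k\to\infty$, uniformly in $a$. For $y\in Pr$ we have $\|E_P(y)\|_2^2=\tau(r)\|y\|_2^2$. So the vector $\zeta=ve_Pv^*\in L^2\langle M,e_P\rangle$ satisfies
\[
\langle a\zeta a^*,\zeta\rangle=\|E_P(v^*av)\|_2^2\geq\tau(r)\langle aea^*,e\rangle-\varepsilon_k\qquad(a\in\U(A_k)),
\]
where $\varepsilon_k\to0$. The projection $(\zeta_k,e_k)$ of the pair $(\zeta,e)$ onto the $A_k$-central vectors lies in the closed convex hull of its orbit under $\U(A_k)$. Hence
\[
\langle\zeta_k,\zeta\rangle\geq\tau(r)\|e_k\|_2^2-\varepsilon_k\geq\tau(r)\tau(e)^2-\varepsilon_k .
\]
So $\zeta_k\neq0$ for large $k$, and $A_k\prec P$.
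\end{proof}

Groups in $\mathcal C$ are properly proximal, and hence not inner amenable \cite{BIP21}. So the results of the previous section apply to them.

\begin{proof}[Proof of Theorem \ref{main}]
Put $M=L(G)$ and take $b_1,b_2$ from Theorem \ref{split}. Since $P$ is $b_2$-bounded, so is $\Delta(P)\subset L(G)\ovt M$, by \eqref{displ}. Lemma \ref{locate} gives $\Delta(P)\prec P\ovt M$. The flip of $M\ovt M$ fixes $\Delta(P)$, so also $\Delta(P)\prec M\ovt P$.

By Theorem \ref{dhi}(1) there are decreasing subgroups $\Sigma_k$ with $P\prec L(\Sigma_k)$ and $Q\prec L(\bigcup_kC_G(\Sigma_k))$. By Lemma \ref{commutant}, one of them, say $\Sigma$, also satisfies $L(\Sigma)\prec P$.

We claim that $b_2$ is bounded on $\Sigma$. Otherwise, take $g_n\in\Sigma$ with $\|b_2(g_n)\|\to\infty$. For $x,y\in G$, the elements $h_n=xg_ny$ also satisfy $\|b_2(h_n)\|\to\infty$. Now $\|E_P(u_{h_n})\|_2^2$ is the Fourier coefficient at $h_n$ of the contraction $E_P(u_{h_n})\in P$. It tends to $0$ because $P$ is $b_2$-bounded. By Theorem \ref{popa} this contradicts $L(\Sigma)\prec P$, and the claim follows.

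Thus $L(\Sigma)$ is $b_2$-bounded, and Lemma \ref{locate} gives $L(\Sigma)\prec^sP$. Since $P$ is regular, we also have $P\prec^sL(\Sigma)$. The same argument with $b_1$ in place of $b_2$ gives such a subgroup for $Q$. Theorem \ref{dhi}(2) completes the proof.
\end{proof}

Recall that the direct factors of a group with trivial center form a Boolean algebra under inclusion. For direct factors $D,D'$ of an icc group we have $L(D)\prec L(D')$ if and only if $D\subset D'$, because non-trivial direct factors are infinite. So Theorem \ref{main} identifies the tensor factors of $L(G)$, taken modulo $\sim$ and ordered by $\prec$, with this Boolean algebra.

\begin{proof}[Proof of Theorem \ref{euclid}]
We may assume that $P$ and $Q$ are both of type II$_1$. Put $\widehat M=M\ovt M$, $\widehat N=N\ovt N$ and $\widehat G=G\times G$, so that $\widehat M=L(\widehat G)\ovt\widehat N$. Let $\theta$ be the automorphism of $\widehat M$ that exchanges the two copies of $P$ and fixes the two copies of $Q$.

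Take $L_t=L_P\boxtimes L_Q$ from Proposition \ref{ground}. The projection $\zeta$ of $\xi_0$ onto $L_t$ is a non-zero $N$-central vector. The unitary $U$ of $L_t\boxtimes L_t$ that exchanges the two copies of $L_P$ satisfies $U(x\eta y)=\theta(x)U(\eta)\theta(y)$ for $x,y\in\widehat M$. So $U(\zeta\otimes\zeta)$ is a non-zero $\theta(\widehat N)$-central vector. It lies in the bimodule of the representation $(g,h)\mapsto\pi_t(g)\otimes\pi_t(h)$ of $\widehat G$, which is mixing. By Lemma \ref{mixing}, $\theta(\widehat N)\prec\widehat N$. Taking commutants in \eqref{tf} and applying the involution $\theta$, we get
\[
\theta(L(\widehat G))\prec L(\widehat G).
\]

Hence $\theta$ acts on the classes of tensor factors $X$ of $\widehat M$ with $X\prec L(\widehat G)$, and it preserves their order. By \eqref{tf} and Theorem \ref{main} for $\widehat G\in\mathcal C$, these classes form the Boolean algebra of direct factors of $\widehat G$. So there are direct factors $G_1,G_2$ of $G$ such that
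\[
\theta(L(G)\otimes1)\sim L(G_2\times G_1).
\]
Since $\theta$ commutes with the flip of $\widehat M$, we also have $\theta(1\otimes L(G))\sim L(G_1\times G_2)$. An order automorphism of a Boolean algebra preserves complements. So $G_2\times G_1$ and $G_1\times G_2$ are complementary in $\widehat G$, which means that $G=G_1\times G_2$.

Finally, $\theta(L(G)\otimes1)\subset\theta(M\otimes1)=Q\ovt P$, with $Q$ in the first copy of $M$ and $P$ in the second. Thus $L(G_2)\ovt L(G_1)\prec Q\ovt P$. By Theorem \ref{popa}(3), this gives $L(G_2)\prec_MQ$ and $L(G_1)\prec_MP$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{upf}]
(1) Apply Theorem \ref{main} to $G_1\times\cdots\times G_n\in\mathcal C$. We get $Q_j\sim L(\prod_{i\in I_j}G_i)$ for non-empty sets $I_j\subset\{1,\dots,n\}$. These sets are disjoint because the $Q_j$ commute. If $k\geq n$, then $k=n$ and each $I_j$ is a singleton. If the $Q_j$ are prime, then $I_1$ is a singleton, and we conclude by passing to $Q_1^c$ and using induction on $n$.

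(2) Write $L(G)\ovt N_1=P\ovt N_2$ with $P\simeq L(G)$. By Theorem \ref{euclid}, either $L(G)\prec P$ or $L(G)\prec N_2$. In the first case $L(G)\sim P$, because $P$ is prime, and so $N_1\sim N_2$. In the second case \eqref{tf} gives $N_2=X\ovt N_3$ with $X\sim L(G)$. Then $N_1\sim P\ovt N_3$, and this factor is an amplification of $N_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
We may assume that $P$ and $Q$ are of type II$_1$. Take a cocycle $b$ that is not a coboundary, and normalize $(\pi,b)$ as in Section 2. This only replaces $K(\pi)$ by a sub-bimodule.

Suppose that $K(\pi)$ has no non-zero central vector for $P$ or for $Q$. By Proposition \ref{stable}(2), both algebras are $b$-bounded. So for some $t>0$, conjugation by the group $\U(P)\U(Q)$ moves $\xi_0\in K(\pi_t)$ by at most $1/4$. Averaging gives an $L(G)$-central vector within $1/4$ of $\xi_0$. Then $\|u_g\xi_0-\xi_0u_g\|\leq1/2$ for all $g\in G$. By \eqref{displ}, $b$ is bounded and hence is a coboundary, which is a contradiction.

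Statement (1) now follows from Lemma \ref{mixing} with $N=\C$. Statement (2) follows from Theorem \ref{popa}, since $K(\ell^2(X))$ is the direct sum of the bimodules $L^2\langle L(G),e_{L(G_x)}\rangle$ over a set of orbit representatives $x$.
\end{proof}

\begin{thebibliography}{dSDK23}\small

\bibitem[Be90]{Be90} {\sc M. E. B. Bekka}, Amenable unitary representations of locally compact groups. {\it Invent. Math.} {\bf 100} (1990), 383--401.

\bibitem[BIP21]{BIP21} {\sc R. Boutonnet, A. Ioana and J. Peterson}, Properly proximal groups and their von Neumann algebras. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 54} (2021), 445--482.

\bibitem[CdSS18]{CdSS18} {\sc I. Chifan, R. de Santiago and W. Sucpikarnon}, Tensor product decompositions of II$_1$ factors arising from extensions of amalgamated free product groups. {\it Comm. Math. Phys.} {\bf 364} (2018), 1163--1194.

\bibitem[Co76]{Co76} {\sc A. Connes}, Classification of injective factors. {\it Ann. of Math. (2)} {\bf 104} (1976), 73--115.

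\bibitem[CSV08]{CSV08} {\sc Y. de Cornulier, Y. Stalder and A. Valette}, Proper actions of lamplighter groups associated with free groups. {\it C. R. Math. Acad. Sci. Paris} {\bf 346} (2008), 173--176.

\bibitem[dSDK23]{dSDK23} {\sc R. de Santiago, P. DeBonis and K. Khan}, McDuff and prime von Neumann algebras arising from Thompson-like groups (2023), arXiv:2312.08345.

\bibitem[dSP18]{dSP18} {\sc R. de Santiago and S. Pant}, Classification of tensor decompositions of II$_1$ factors associated with poly-hyperbolic groups (2018), arXiv:1802.09083.

\bibitem[Dr21]{Dr21} {\sc D. Drimbe}, Product rigidity in von Neumann and C$^*$-algebras via s-malleable deformations. {\it Comm. Math. Phys.} {\bf 388} (2021), 329--349.

\bibitem[DHI19]{DHI19} {\sc D. Drimbe, D. Hoff and A. Ioana}, Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups. {\it J. Reine Angew. Math.} {\bf 757} (2019), 197--246.

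\bibitem[Ef75]{Ef75} {\sc E. G. Effros}, Property $\Gamma$ and inner amenability. {\it Proc. Amer. Math. Soc.} {\bf 47} (1975), 483--486.

\bibitem[Fa03]{Fa03} {\sc D. S. Farley}, Proper isometric actions of Thompson's groups on Hilbert space. {\it Int. Math. Res. Not.} (2003), no. 45, 2409--2414.

\bibitem[Ge98]{Ge98} {\sc L. Ge}, Applications of free entropy to finite von Neumann algebras II. {\it Ann. of Math. (2)} {\bf 147} (1998), 143--157.

\bibitem[Io12]{Io12} {\sc A. Ioana}, Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors. {\it Geom. Funct. Anal.} {\bf 22} (2012), 699--732.

\bibitem[Is20]{Is20} {\sc Y. Isono}, On fundamental groups of tensor product II$_1$ factors. {\it J. Inst. Math. Jussieu} {\bf 19} (2020), 1121--1139.

\bibitem[IM22]{IM22} {\sc Y. Isono and A. Marrakchi}, Tensor product decompositions and rigidity of full factors. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 55} (2022), 109--139.

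\bibitem[KW26]{KW26} {\sc M. Kumar and M. Wirth}, Coarse rigidity in von Neumann algebras via derivations (2026), {\it Preprint}, arXiv:2609.26496.

\bibitem[Oz04]{Oz04} {\sc N. Ozawa}, Solid von Neumann algebras. {\it Acta Math.} {\bf 192} (2004), 111--117.

\bibitem[OP04]{OP04} {\sc N. Ozawa and S. Popa}, Some prime factorization results for type II$_1$ factors. {\it Invent. Math.} {\bf 156} (2004), 223--234.

\bibitem[OP10]{OP10} {\sc N. Ozawa and S. Popa}, On a class of II$_1$ factors with at most one Cartan subalgebra, II. {\it Amer. J. Math.} {\bf 132} (2010), 841--866.

\bibitem[Pe09]{Pe09} {\sc J. Peterson}, $L^2$-rigidity in von Neumann algebras. {\it Invent. Math.} {\bf 175} (2009), 417--433.

\bibitem[PS12]{PS12} {\sc J. Peterson and T. Sinclair}, On cocycle superrigidity for Gaussian actions. {\it Ergodic Theory Dynam. Systems} {\bf 32} (2012), 249--272.

\bibitem[Po83]{Po83} {\sc S. Popa}, Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras. {\it J. Operator Theory} {\bf 9} (1983), 253--268.

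\bibitem[Po06]{Po06} {\sc S. Popa}, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. {\it Invent. Math.} {\bf 165} (2006), 369--408.

\bibitem[Po08]{Po08} {\sc S. Popa}, On the superrigidity of malleable actions with spectral gap. {\it J. Amer. Math. Soc.} {\bf 21} (2008), 981--1000.

\bibitem[Sh00]{Sh00} {\sc Y. Shalom}, Rigidity of commensurators and irreducible lattices. {\it Invent. Math.} {\bf 141} (2000), 1--54.

\bibitem[Si11]{Si11} {\sc T. Sinclair}, Strong solidity of group factors from lattices in $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$. {\it J. Funct. Anal.} {\bf 260} (2011), 3209--3221.

\bibitem[SW13]{SW13} {\sc J. O. Sizemore and A. Winchester}, Unique prime decomposition results for factors coming from wreath product groups. {\it Pacific J. Math.} {\bf 265} (2013), 221--232.

\end{thebibliography}
\end{document}
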